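# The limits of transference: pseudorandom sets with no arithmetic progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gowers and Green asked whether uniformity in a sufficiently high Gowers norm is enough for a relative Szemerédi theorem. We show that it does not force even one three-term progression. For every $k\ge3$ we construct sets in $\mathbb Z/N\mathbb Z$ that have no $k$-term progression, are almost as large as the largest such sets, and contain the random number of every configuration that does not itself contain a $k$-term progression.

The same construction shows that the Conlon–Fox–Zhao relative Szemerédi theorem fails if its single largest linear forms condition is omitted, and that the multidimensional theorem requires exponentially many forms, however they are chosen. A variant proves the sparse forcing conjecture of Sah, Sawhney, Tidor and Zhao. Finally, the dense model theorem for the $U^s$ norm holds for $U^{s+1}$-uniform majorants and fails for $U^s$-uniform ones.

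## 1. Introduction

Throughout, $N$ is a large prime and $\mathbb Z_N=\mathbb Z/N\mathbb Z$. A *$k$-AP* is a $k$-term arithmetic progression with nonzero difference. For nonempty $A\subset\mathbb Z_N$ put $\nu_A=(N/|A|)1_A$. A *system* is a finite set $\Phi$ of nonconstant integer polynomials in any number of variables, and
$$t_\Phi(A)=\mathbb E_x\prod_{\phi\in\Phi}\nu_A(\phi(x)),$$
where each variable ranges over $\mathbb Z_N$. A *linear forms condition* requires that $t_\Phi(A)\to1$ for specified systems of linear forms. For example, $\|\nu_A-1\|_{U^s}\to0$ is the condition for all subsets of the cube $\{x+\omega\cdot h:\omega\in\{0,1\}^s\}$.

### 1.1 Previous results

Green and Tao [8] proved that relatively dense subsets of sufficiently pseudorandom sets contain $k$-APs. In his account of their argument, Gowers [7, §4] asked whether their transference theorem holds if the majorant $\nu$ merely has $\|\nu-1\|_{U^r}$ small for some $r$. The question has two readings.

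**Does uniformity give progressions?** This is the question of Gowers and Green as formulated by Conlon, Fox and Zhao [3, §7], who note that it is not even known whether $\nu$ itself must contain a progression. The following was known.

- A linear forms condition with $k2^{k-1}$ forms suffices [3]. So does the density-dependent bound $\|\nu_A-1\|_{U^{k-1}}=o((|A|/N)^{k-1})$ [5].
- Bennett and Bohman [2] constructed $U^s$-uniform sets with no $(2^{s-1}+1)$-AP. For 3-APs this covers only $s=2$.
- Shao [12] recently constructed, for each $s$, $U^s$-uniform sets with $o(|A|^3/N)$ three-term progressions. He left open whether some $s$ forces at least one 3-AP, in $A$ or in its dense subsets [12, §4]. He observed that in $\mathbb F_3^n$ the answer is yes, with $s=5$.

**Does uniformity give a dense model?** Dodos and Kanellopoulos [6] showed that if $\|\nu-1\|_{U^{2s}}$ is small, then every $0\le f\le\nu$ is close in $U^s$ to a $[0,1]$-valued function.

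### 1.2 New results

Let $\rho_k(N)$ be the largest density of a subset of $\mathbb Z_N$ with no $k$-AP.

**Theorem 1.** *Let $k\ge3$. There are sets $A=A_N\subset\mathbb Z_N$ of density $\rho_k(N)^{1+o(1)}$, with no $k$-AP, such that $t_\Phi(A)\to1$ for every system $\Phi$ that contains no $k$-AP of polynomials. In particular $\|\nu_A-1\|_{U^s}\to0$ for every $s$.*

*For each fixed $s$ there are also 3-AP-free sets of density $\exp(-O_s(\sqrt{\log N}))$ with $\|\nu_A-1\|_{U^s}\le(\log N)^{-c_s}$, where $c_s>0$.*

This answers both of Shao's questions negatively in $\mathbb Z_N$. It also gives a complete classification: for sets of density $N^{-o(1)}$, a linear forms condition forces a $k$-AP if and only if one of its systems already contains one.

Next we consider conditions that do contain progressions. Take variables $x_i^{(h)}$ for $1\le i\le k$ and $h\in\mathbb N=\{0,1,\dots\}$, and put
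$$\psi_j(\omega)=\sum_{i=1}^k(i-j)\,x_i^{(\omega_i)}\qquad(1\le j\le k,\ \omega\in\mathbb N^k).$$
Call any finite set of these forms *simplicial*. These are the systems that arise from the hypergraph approach to Szemerédi's theorem. Let $\Gamma_k$ consist of the $k2^{k-1}$ forms with $\omega\in\{0,1\}^k$. The relative Szemerédi theorem [3, Theorem 2.4] assumes $t_\Phi\to1$ for all $\Phi\subseteq\Gamma_k$.

A *corner* in $\mathbb Z_N^{k-1}$ is a tuple $(z,z+de_2,\dots,z+de_k)$ with $d\neq0$, where $e_2,\dots,e_k$ is the standard basis. The relative theorem for corners [3, Theorem 3.1] also uses systems of at most $k2^{k-1}$ forms. Here a system consists of nonconstant integer polynomial maps to $\mathbb Z^{k-1}$, and $t_\Phi$ is defined as before.

**Theorem 2.** *Let $k\ge3$.*

*(a) There are $A\subset S\subset\mathbb Z_N$, with $|S|=N^{1-o(1)}$ and $|A|\sim|S|/2$, such that $A$ has no $k$-AP and $t_\Phi(S)\to1$ for every simplicial system with fewer than $k2^{k-1}$ forms. The same limit holds for every system with no $k$-AP, while $t_{\Gamma_k}(S)\to2$.*

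*(b) There are $A\subset S\subset\mathbb Z_N^{k-1}$, with $|S|=N^{k-1-o(1)}$ and $|A|\sim2^{-k}|S|$, such that $A$ has no corner and $t_\Phi(S)\to1$ for every system with fewer than $2^{k-1}$ members.*

By (a), the theorem of [3] becomes false if the one condition $t_{\Gamma_k}\to1$ is dropped. By (b), the number of forms needed for the relative corners theorem lies between $2^{k-1}$ and $k2^{k-1}$.

For graphs, Sah, Sawhney, Tidor and Zhao [11] showed that random-like counts of all triangle-free graphs do not force a random-like triangle count at density $n^{-o(1)}$. They conjectured that no finite family is *sparse forcing*: random-like counts for that family never force random-like counts for all $F$, even when every normalized count converges to a limit at most $C^{e(F)}$.

**Theorem 3.** *Let $t>u\ge2$. There are $u$-uniform hypergraphs $G_n$ on $n$ vertices, of density $p=n^{-o(1)}$, with no clique on $t$ vertices, such that*
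$$\hom(F,G_n)\sim p^{e(F)}n^{v(F)}$$
*for every $u$-uniform $F$ with no clique on $t$ vertices.*

With $u=2$, every normalized count tends to $0$ or $1$. Hence no family of bounded clique number is sparse forcing, which proves the conjecture.

Finally, we find the exact order of uniformity in the second reading of Gowers's question.

**Theorem 4.** *Let $s\ge2$. For every $\eta>0$ there is $\varepsilon>0$ with the following property. If $0\le f\le\nu$ on $\mathbb Z_N$ and $\|\nu-1\|_{U^{s+1}}\le\varepsilon$, then $\|f-g\|_{U^s}\le\eta$ for some $g:\mathbb Z_N\to[0,1]$. This is false with $U^s$ in place of $U^{s+1}$.*

Two questions remain open. For one-dimensional progressions, we do not rule out a smaller sufficient condition that uses non-simplicial systems. We also do not know whether the Gowers norms in Theorem 1 can be as small as a power of the density.

### 1.3 The idea

Let $q\equiv3\pmod4$ be prime. Let $A_i\subset\mathbb F_q^m$ consist of the vectors whose $i$th coordinate is zero and whose other coordinates are nonzero squares. Suppose $x+z=2y$ in $\bigcup_jA_j$, with $y\in A_i$. Then $x_i=-z_i$, which forces $x_i=z_i=0$. So every 3-AP lies inside a single $A_i$.

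Nevertheless, the union is highly uniform when $m$ is slightly smaller than $q$. Each quadratic residue condition causes an error $O(1/q)$, so we can afford to impose $m$ of them. The conditions $x_i=0$ are far from uniform, but they are averaged over $m$ choices of $i$. The same averaging lets us thin each $A_i$ independently to a progression-free set.

Products of many nearly uniform conditions were used in [11, 12] to distort counts. The new ingredient is the exceptional coordinate, which lets us forbid configurations outright. We pass to $\mathbb Z_N$ by random dilations, as in [9, 12].

## 2. Blocks and amplification

Let $J$ be a finite set with $|J|\ge2$, and let $\tau\ge0$. A *$\tau$-block* is a family $(\eta_j)_{j\in J}$ of nonnegative random variables such that
$$\mathbb E\prod_{j\in J'}\eta_j=1\quad(J'\subsetneq J),\qquad \mathbb E\prod_{j\in J}\eta_j=\tau .$$
For $\tau\le2$, take $\eta_j=1+\epsilon_j$, where $\epsilon\in\{\pm1\}^J$ has law $2^{-|J|}(1+(\tau-1)\prod_j\epsilon_j)$. For larger $\tau$, multiply independent blocks coordinatewise. We always use these blocks, which are bounded in terms of $\tau$. In a $0$-block, some $\eta_j$ always vanishes.

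Consider a product of distinct variables drawn from independent blocks. Its expectation is the product of the parameters of the *complete* blocks, meaning those all of whose variables occur.

**Lemma 5.** *Let $r,K\ge2$ be integers, let $m=K^{2r}$, and let $K^2m\le q\le2K^2m$. Let $(\gamma,\alpha)$ be a random pair of nonnegative functions on a set $\Omega$. Take independent copies $(\gamma_i,\alpha_i)$ and put*
$$\nu=\frac1m\sum_{i=1}^m\gamma_i\prod_{i'\ne i}\alpha_{i'}.\tag{1}$$
*Let $F\subset\Omega$ with $|F|\le r$. For $P\subset F$ put $E(P)=\mathbb E\prod_{x\in P}\gamma(x)\prod_{x\in F\setminus P}\alpha(x)$. Suppose that*

1. *$E(\emptyset)=1+O(K/q)$;*
2. *$E(\{x\})=\tau_x+O(1/K)$ for each $x\in F$, where $\tau_x=O(1)$;*
3. *$E(P)=O(q^{|P|-2})$ whenever $|P|\ge2$.*

*Then*
$$\mathbb E\prod_{x\in F}\nu(x)=\prod_{x\in F}\tau_x+O(1/K).$$
*The implied constant depends only on $r$ and the constants in the hypotheses.*

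*Proof.* Expand the product, and group the elements of $F$ that receive the same index $i$. By independence, the expectation is
$$\sum_\pi\frac{m(m-1)\cdots(m-|\pi|+1)}{m^{|F|}}\,E(\emptyset)^{m-|\pi|}\prod_{P\in\pi}E(P),$$
summed over partitions $\pi$ of $F$. Since $mK/q\le1/K$, we have $E(\emptyset)^{m-|\pi|}=1+O(1/K)$. The partition into singletons therefore gives the main term.

Any other partition contributes $O\big(\prod_{P\in\pi}m^{1-|P|}E(P)\big)$. Each singleton gives a factor $O(1)$. Each larger part gives a factor $O((q/m)^{|P|-2}/m)=O(K^{-4})$. ∎

## 3. Random pattern-free sets with bounded correlations

A *shape* is a tuple $\mathbf c=(c_1,\dots,c_k)$ of $k\ge3$ distinct integers with $c_1=0$ and greatest common divisor $1$. A *pattern* in an abelian group is an ordered tuple $(x+c_1d,\dots,x+c_kd)$ with $d\ne0$. Fix a shape and an integer $r\ge2$. Implied constants may depend on both.

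We need two standard facts.

*Lifting.* There is $L=L(\mathbf c)\ge 1$ such that, for every modulus $b$, integers $u_j\in[0,b/L)$ that form a pattern modulo $b$ also form a pattern in $\mathbb Z$. Indeed, choose integers $h_j$ with $\sum h_jc_j=1$, and put $d'=\sum h_j(u_j-u_1)$. Then $d'\equiv d\pmod b$. Each $u_j-u_1-c_jd'$ is a multiple of $b$ of size $O(b/L)$, so it vanishes if $L$ is large.

*Behrend's bound.* Every $\mathbb Z/b\mathbb Z$ has a pattern-free subset of density $\exp(-O(\sqrt{\log b}))$. This follows from lifting and Behrend's sphere construction [1]. The construction applies to any shape, because a line meets a sphere in at most two points.

The next lemma uses random translates of Behrend sets at many scales, as in Shmerkin's construction of progression-free Salem sets [13].

**Lemma 6.** *Suppose $B\subset\mathbb Z_N$ is pattern-free and has density at least $e^{-\lambda}$, where $\lambda\ge1$. There is a random function $w:\mathbb Z_N\to[0,e^{\lambda+O(\sqrt\lambda)}]$ with pattern-free support such that $\mathbb Ew(x)=1$ for all $x$, and*
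$$\mathbb E\prod_{x\in X}w(x)=O(1)\qquad\text{for all }X\subset\mathbb Z_N,\ |X|\le r.$$

*Proof.* Put $b_s=2^{2^s}$ and $M_s=b_1\cdots b_s$, with $M_0=1$. Let $t$ be least with $M_t\ge e^{2r\lambda}$, so that $2^t=O(\lambda)$. Choose pattern-free sets $B_s\subset\mathbb Z/b_s\mathbb Z$ by Behrend's bound, and put $\Delta_s=b_s/|B_s|$. Then
$$\Pi_s:=\Delta_1\cdots\Delta_s=\exp(O(2^{s/2})).$$

Choose independent uniformly random functions
$$\xi_s:\mathbb Z/M_{s-1}\mathbb Z\to\mathbb Z/b_s\mathbb Z\quad(1\le s\le t),\qquad \xi:\mathbb Z/M_t\mathbb Z\to\mathbb Z_N.$$
Identify $\mathbb Z_N$ with $\{0,\dots,N-1\}$, let $I=[0,N/L)\cap\mathbb Z$, and define
$$w_0(u)=\nu_I(u)\,\nu_B(u+\xi(u))\prod_{s=1}^t\Delta_s1_{B_s}\big(\lfloor u/M_{s-1}\rfloor+\xi_s(u)\big).$$
Let $w=w_0\circ\ell$, where $\ell$ is an independent uniformly random affine bijection of $\mathbb Z_N$. Then $\mathbb Ew(x)=1$ and $w\le Le^\lambda\Pi_t=e^{\lambda+O(\sqrt\lambda)}$.

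A pattern in the support of $w_0$ lifts to an integer pattern, with difference $d$ say. If $M_t\mid d$, then $\xi$ is constant on it, and we obtain a pattern in $B$. Otherwise choose $s$ with $M_{s-1}\mid d$ and $M_s\nmid d$. Then $\xi_s$ is constant on it, and we obtain a pattern in $B_s$ with difference $d/M_{s-1}$. Both cases are impossible.

Now let $2\le|X|\le r$. Given $\ell$, let $s\in[0,t]$ be largest such that two elements of $\ell(X)$ are congruent modulo $M_s$. The map $\ell$ sends any two distinct points to a uniformly random pair of distinct points. Hence a given $s$ occurs with probability at most $r^2/M_s$.

If $s<t$, each of $\xi_{s+2},\dots,\xi_t,\xi$ is evaluated at distinct arguments, so the corresponding factors average to $1$. The conditional expectation is then at most $(L\Pi_{s+1})^r$. If $s=t$, it is at most $(Le^\lambda\Pi_t)^r\le(L\Pi_t)^rM_t^{1/2}$. Since $M_s=2^{2^{s+1}-2}$, the total is
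$$O\Big(\sum_{s\ge0}M_s^{-1/2}\exp(O(2^{s/2}))\Big)=O(1).\qquad∎$$

## 4. Prescribing the weight of a pattern

The following theorem is our main construction. It produces sparse coloured sets that look locally like independent random sets, except that each pattern carries an arbitrary prescribed weight. Weight zero is enforced exactly.

Fix a finite set $\Sigma$ and a function $T:\Sigma^k\to[0,\infty)$. Constants may now also depend on these. For a finite subset $X$ of an abelian group and a colouring $\sigma:X\to\Sigma$, put
$$T(X,\sigma)=\prod_{\text{patterns }(x_1,\dots,x_k)\text{ in }X}T(\sigma(x_1),\dots,\sigma(x_k)).$$

**Theorem 7.** *Suppose $\mathbb Z_N$ has a pattern-free subset of density at least $e^{-\lambda}$, where $1\le\lambda\le\log N$. There are $p\ge e^{-\lambda-O(\sqrt\lambda)}$ and random disjoint sets $S_a\subset\mathbb Z_N$, for $a\in\Sigma$, with the following properties.*

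*(a) If $T(a_1,\dots,a_k)=0$, then $S_{a_1}\times\dots\times S_{a_k}$ contains no pattern.*

*(b) Uniformly over all $X\subset\mathbb Z_N$ with $|X|\le r$ and all $\sigma:X\to\Sigma$,*
$$p^{-|X|}\,\mathbb P\big(x\in S_{\sigma(x)}\text{ for all }x\in X\big)=T(X,\sigma)+O(\lambda^{-1/(4r)}).$$

*Proof.* Let $K$ be the larger of $\lceil\lambda^{1/(4r)}\rceil$ and a sufficiently large integer constant. Put
$$m=K^{2r},\qquad n=Km,\qquad q=Kn.$$
Then $m=O(\sqrt\lambda)$ and $q\le N$. Write $\|\cdot\|$ for distance to zero in $\mathbb T=\mathbb R/\mathbb Z$.

**Construction.** Choose $\beta\in\mathbb T$, $\theta\in\mathbb Z_N$ and $a^*\in\Sigma$ uniformly, and choose $w$ as in Lemma 6, all independently. Put
$$y(x)=\beta+\theta x/N.$$
For $z\ne0$ in $\mathbb Z_N$, the point $\theta z/N$ lies in any given arc of length $\delta\ge1/q$ with probability $O(\delta)$. We use this repeatedly.

Given these choices, take an independent $T(a^*,b)$-block $(\eta_{e,b,j})_{2\le j\le k}$ for each $e\in\mathbb Z/n\mathbb Z$ and each $b=(b_2,\dots,b_k)\in\Sigma^{k-1}$. For $2\le j\le k$, say that $x$ *reads* $(e,j)$ if
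$$\Big\|y(x)-\frac{c_je}n\Big\|\le\frac{|c_j|}{2n}+\frac1q.$$
Each $x$ reads $O(1)$ pairs.

Let $C=\max|c_j|$ and $Q=\prod_{j\ge2}|c_j|$. The set
$$Z=\{v\in\mathbb T:\|Qv\|\le3CQ/q\}$$
is a union of $O(1)$ arcs of length $O(1/q)$, and it contains $[-1/q,1/q]$. On $\Omega=\mathbb Z_N\times\Sigma$ define
$$\gamma(x,a)=\frac{|\Sigma|q}2\,1[a=a^*]\,1\big[\|y(x)\|\le1/q\big]\,w(x),$$
$$\alpha(x,a)=1[y(x)\notin Z]\prod_{(e,j)\text{ read by }x}\ \prod_{b:\,b_j=a}\eta_{e,b,j}.$$
Note that $\alpha=O(1)$. Define $\nu$ by (1), using a subscript $i$ for the data of the $i$th copy. Then $\nu\le1/p$ for a deterministic $p\ge e^{-\lambda-O(\sqrt\lambda)}$.

If $\nu(x,a)>0$, exactly one index $i$ has $y_i(x)\in Z$. Call it the *label* of $x$. Only the $i$th summand of (1) is then positive, and $a=a_i^*$. Thus each $x$ has $\nu(x,a)>0$ for at most one $a$. Given $\nu$, place $x$ in $S_a$ with probability $p\nu(x,a)$, independently for different $x$.

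**Two observations.** Let $x_j=x_1+c_jd$ be a pattern with $\|y(x_1)\|\le1/q$, and put $v=\theta d/N-e/n$.

- (R1) If $\|v\|\le1/(2n)$, then $x_j$ reads $(e,j)$ for every $j\ge2$.
- (R2) If $x_j$ reads $(e,j)$ for every $j\ge2$, then $\|v\|\le1/(2n)+2/q$.

The first is the triangle inequality. For the second, we have $\|c_jv\|\le|c_j|/(2n)+2/q$ for all $j\ge2$. The $c_j$ have greatest common divisor $1$, so $\|v\|=O(1/n)$. As $n$ is large, this gives $\|c_2v\|=|c_2|\|v\|$, and (R2) follows.

**Proof of (a).** Let $x_j=x_1+c_jd$ be a pattern with $\nu(x_j,a_j)>0$ for every $j$. Let $i$ be the label of $x_1$.

Suppose that another $x_j$ has label $i$. Then $\|c_j\theta_id/N\|\le2/q$, so $\|Q\theta_id/N\|\le2Q/q$. Hence $y_i(x_l)\in Z$ for every $l$. All the terms therefore have label $i$ and lie in the support of $w_i$, which is impossible.

It follows that $\alpha_i(x_j,a_j)>0$ for every $j\ge2$. Choose $e$ as in (R1), and let $b=(a_2,\dots,a_k)$. In the $i$th copy, every variable $\eta_{e,b,j}$ is then positive. These variables form a $T(a_1,\dots,a_k)$-block, so $T(a_1,\dots,a_k)\ne0$.

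**Proof of (b).** The left side of (b) equals $\mathbb E\prod_{x\in X}\nu(x,\sigma(x))$. We verify the hypotheses of Lemma 5, identifying $x$ with $(x,\sigma(x))$. Observe that if $x$ reads $(e,j)$ and $x'$ reads $(e,j')$, then
$$\|c_{j'}y(x)-c_jy(x')\|=O(1/n).\tag{2}$$

*Hypothesis 1.* If $(x,j)\ne(x',j')$, then (2) has probability $O(1/n)$. This follows from the randomness of $\beta$ when $j\ne j'$, and from that of $\theta$ when $j=j'$. Also $\mathbb P(y(x)\in Z)=O(1/q)$. Outside these events, each block contributes at most one variable, so no block is complete. Thus $E(\emptyset)=1+O(1/n)=1+O(K/q)$.

*Hypothesis 2.* Fix $x_1\in X$. Then $E(\{x_1\})$ is the expectation of $\prod_{x\ne x_1}\alpha(x,\sigma(x))$ conditional on $a^*=\sigma(x_1)$ and $\|y(x_1)\|\le1/q$. Under this conditioning, $\theta$ is still uniform and independent of $y(x_1)$. We discard three events, in which $x,x'$ range over $X\setminus\{x_1\}$.

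- Some $y(x)$ lies in $Z$. This has probability $O(1/q)$.
- Relation (2) holds for some $(x,j),(x',j')$ with $c_{j'}(x-x_1)\ne c_j(x'-x_1)$. This has probability $O(1/n)$.
- Some pattern in $X$ with first term $x_1$ has a difference $d$ for which $\theta d/N$ is within $2/q$ of one of the $n$ points $(e+\frac12)/n$. This has probability $O(n/q)=O(1/K)$.

Suppose none of these occurs. For each $e$, all pairs $(x,j)$ such that $x$ reads $(e,j)$ satisfy $x=x_1+c_jd$ for a single $d\ne0$. In particular, no variable $\eta_{e,b,j}$ occurs twice.

By (R1) and (R2), complete blocks correspond bijectively to patterns $(x_1,\dots,x_k)$ in $X$ with first term $x_1$. The block of such a pattern has $b_j=\sigma(x_j)$, and $e/n$ is the grid point nearest to $\theta d/N$. Hence
$$E(\{x_1\})=\prod_{\substack{\text{patterns in }X\\ \text{with first term }x_1}}T(\sigma(x_1),\dots,\sigma(x_k))+O(1/K).$$

*Hypothesis 3.* Two distinct points both satisfy $\|y(x)\|\le1/q$ with probability $O(q^{-2})$. Since $\alpha=O(1)$ and $w$ is independent of $y$, Lemma 6 gives $E(P)=O(q^{|P|-2})$.

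Lemma 5 now proves (b). ∎

Let $\rho=\rho(N)$ be the largest density of a pattern-free subset of $\mathbb Z_N$.

**Corollary 8.** *There are disjoint sets $S_a\subset\mathbb Z_N$ satisfying Theorem 7(a), and numbers $p\ge\rho^{1+o(1)}=N^{-o(1)}$, such that for every system $\Phi$ and every $\sigma:\Phi\to\Sigma$,*
$$p^{-|\Phi|}\,\mathbb E_x\prod_{\phi\in\Phi}1_{S_{\sigma(\phi)}}(\phi(x))\longrightarrow T(\Phi,\sigma).\tag{3}$$
*In particular $|S_a|\sim pN$.*

*Proof.* Take $\lambda=\log(1/\rho)$. Then $\lambda\to\infty$ by Szemerédi's theorem [14], and $\lambda=O(\sqrt{\log N})$ by Behrend's bound. Fix finitely many coloured systems, and choose $r$ at least twice the size of each. Apply Theorem 7, and let $Y$ be the left side of (3).

By the Schwartz–Zippel lemma, for all but an $O(1/N)$ proportion of $x$, the values $\phi(x)$ are distinct and their patterns are exactly those of $\Phi$. The exceptional $x$ contribute $O(p^{-r}/N)=N^{-1+o(1)}$. Hence $\mathbb EY=T(\Phi,\sigma)+O(\lambda^{-1/(4r)})$.

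The square $Y^2$ is the same count for two copies of $\Phi$ in disjoint variables. No pattern meets both copies. Otherwise a term from one copy would be a linear combination of two terms from the other, and so would be constant. The same argument therefore gives $\mathbb EY^2=T(\Phi,\sigma)^2+O(\lambda^{-1/(4r)})$, whence
$$\mathbb E\big(Y-T(\Phi,\sigma)\big)^2=O(\lambda^{-1/(4r)}).\tag{4}$$
Summing over the chosen systems, we find one outcome in which every error is $O(\lambda^{-1/(8r)})$.

There are countably many coloured systems. Let the finite list grow sufficiently slowly with $N$ that the errors tend to zero and $\log(1/p)\le(1+o(1))\lambda$. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Apply Corollary 8 with $\mathbf c=(0,1,\dots,k-1)$, one colour, and $T=0$. This gives the first assertion.

The forms $x+\omega\cdot h$ contain no 3-AP, and
$$\|\nu_A-1\|_{U^s}^{2^s}=\sum_\Phi(-1)^{|\Phi|}t_\Phi(A),$$
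where $\Phi$ ranges over subsets of the cube. So this norm tends to zero. For the quantitative statement, use $k=3$, $r=2^{s+1}$ and $\lambda=C_0\sqrt{\log N}$ in Theorem 7, with $C_0$ large, and apply (4) to the subsets of the cube. ∎

For Theorem 2 we need an elementary fact.

**Lemma 9.** *Let $\mathcal Z$ be a finite nonempty subset of a product of $k$ sets. Suppose it meets every axis-parallel line in an even number of points. Then each projection of $\mathcal Z$ that forgets one coordinate has at least $2^{k-1}$ elements.*

*Proof.* In each direction, $\mathcal Z$ has at least two nonempty slices, and each slice satisfies the hypothesis in dimension $k-1$. By induction, every such set in dimension $k$ has at least $2^k$ points. A nonempty slice therefore has at least $2^{k-1}$ points, and it projects injectively. ∎

**Proof of Theorem 2(a).** Apply Corollary 8 with $\mathbf c=(0,1,\dots,k-1)$, $\Sigma=\{\pm1\}$ and
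$$T(a_1,\dots,a_k)=\sqrt{1-a_1\cdots a_k}.$$
Put $A=S_{+1}$ and $S=S_{+1}\cup S_{-1}$. Then $A$ has no $k$-AP.

Each $k$-AP in a system $\Phi$, regarded as a set $R$, gives two ordered patterns. Averaging (3) over colourings gives
$$t_\Phi(S)\longrightarrow\mathbb E_\sigma\prod_R\Big(1-\prod_{\phi\in R}\sigma(\phi)\Big)=\sum_{\mathcal Z}(-1)^{|\mathcal Z|}.\tag{5}$$
The sum is over families $\mathcal Z$ of $k$-APs in $\Phi$ that cover each member of $\Phi$ an even number of times. If $\Phi$ has no $k$-AP, the limit is $1$.

We claim that the $k$-APs among the simplicial forms are exactly the sets $\{\psi_1(\omega),\dots,\psi_k(\omega)\}$. Along a $k$-AP, the coefficient of any variable is an affine function of the position. It therefore vanishes either always or at most once. Since $k\ge3$, any two variables that occur in the progression occur together in one of its forms. So for each $i$ at most one variable $x_i^{(h)}$ occurs. All $k$ forms thus come from one $\omega$, proving the claim.

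The form $\psi_j(\omega)$ determines, and is determined by, $j$ and $(\omega_i)_{i\ne j}$. For simplicial $\Phi$, a family $\mathcal Z$ in (5) is therefore a subset of $\mathbb N^k$ that meets every axis-parallel line evenly. If it is nonempty, Lemma 9 gives $|\Phi|\ge k2^{k-1}$. For smaller simplicial systems the limit is thus $1$.

For $\Gamma_k$ the only such families are $\emptyset$ and $\{0,1\}^k$, so the limit is $2$. ∎

**Proof of Theorem 2(b).** By diagonalization it suffices to treat finitely many systems. We first choose a shape $\mathbf c$ such that the map $\pi(z)=\sum_{j\ge2}c_jz_j$ has two properties on each of them.

- It sends the members to distinct nonconstant polynomials.
- A tuple of members is sent to a pattern only if it is a corner.

To see that this is possible, regard $c_2,\dots,c_k$ as indeterminates. Suppose distinct members $\phi_1,\dots,\phi_k$ satisfy
$$c_2\,\pi(\phi_j-\phi_1)=c_j\,\pi(\phi_2-\phi_1)\qquad(3\le j\le k)$$
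identically in $\mathbf c$. Setting $c_2=0$ shows that $\phi_2-\phi_1=de_2$ for some polynomial $d$. It follows that $\phi_j-\phi_1=de_j$ for all $j\ge2$, so the tuple is a corner. Thus both properties, and distinctness of the $c_j$, hold off the zero sets of finitely many nonzero homogeneous polynomials. Choose an integer point off these sets and divide by the greatest common divisor.

Apply Corollary 8 with this shape, with $\Sigma=\{\pm1\}^k$, and with
$$T(a_1,\dots,a_k)=1-\prod_{j=1}^ka_j(j),$$
where $a_j(j)$ is the $j$th coordinate of $a_j$. Put $S=\pi^{-1}(\bigcup_aS_a)$ and $A=\pi^{-1}(S_{(1,\dots,1)})$. Since $\pi$ sends corners to patterns, $A$ has no corner.

As in (5), $t_\Phi(S)\to\sum_{\mathcal Z}(-1)^{|\mathcal Z|}$. The sum is now over families of corners in $\Phi$ such that, for each $j$, every member of $\Phi$ is the $j$th point of an even number of them.

Give the corner $(z,z+de_2,\dots,z+de_k)$ the coordinates $(z_1,\dots,z_k)$, where $z_1=d+z_2+\dots+z_k$. Its $j$th point determines, and is determined by, $(z_i)_{i\ne j}$. By Lemma 9, a nonempty $\mathcal Z$ forces $|\Phi|\ge2^{k-1}$. For smaller systems the limit is $1$. ∎

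## 6. Proof of Theorem 3

A *$u$-weighting of complexity at most $M$* is a function $W:\binom{[n]}u\to[0,M]$ for which there is a colouring $[n]\to[M]$ such that $W(f)$ depends only on the multiset of colours in $f$. For $F\subset\binom{[n]}u$, let $F^+$ be the family of $(u+1)$-sets all of whose $u$-subsets lie in $F$.

**Lemma 10.** *Given $u\ge2$, $M$, $r\ge 2$ and $\varepsilon>0$, there is $M'$ with the following property. For every $n$ and every $(u+1)$-weighting $T$ of complexity at most $M$, there is a random $u$-weighting $W$ of complexity at most $M'$ such that:*

*(a) if $T(R)=0$, then $W$ vanishes on some $u$-subset of $R$;*

*(b) $\big|\mathbb E\prod_{f\in F}W(f)-\prod_{R\in F^+}T(R)\big|\le\varepsilon$ whenever $|F|\le r$.*

*Proof.* Implied constants here depend only on $u,M,r$. Take $K$ large, $m=K^{2r}$, and a prime $q\in[K^2m,2K^2m]$. Let $\sigma$ be the colouring for $T$. Regard $T$ as a function of multisets of colours, with value $0$ on multisets that do not occur.

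A *key* is a pair $\kappa=(c,Y)$, where $Y\subset\mathbb F_q$ is a $u$-set with sum zero and $c\in\mathbb F_q\setminus Y$. For each key and each $b:Y\cup\{c\}\to[M]$, take an independent $T(b)^{1/(u+1)}$-block $(\eta_{\kappa,b,j})_{j\in Y}$. Independently, choose $y:[n]\to\mathbb F_q$ uniformly at random.

For a $u$-set $f$ and $z\in f$, put
$$j(f,z)=-\sum_{v\in f\setminus\{z\}}y(v).$$
Call $f$ *regular* if $y$ is injective on $f$ and $j(f,z)\notin y(f)$ for all $z\in f$. In that case
$$\kappa(f,z)=\big(y(z),\ y(f\setminus\{z\})\cup\{j(f,z)\}\big)$$
is a key. Define
$$\gamma(f)=q\cdot1\Big[y\text{ is injective on }f\text{ and }\sum_{v\in f}y(v)=0\Big],$$
$$\alpha(f)=1[f\text{ is regular}]\prod_{z\in f}\ \prod_{b:\ b\circ y=\sigma\text{ on }f}\eta_{\kappa(f,z),\,b,\,j(f,z)}.$$
Then $\alpha=O(1)$. Define $W$ by (1). It is bounded independently of $n$, and $W(f)$ depends only on the colours $(\sigma(v),y_1(v),\dots,y_m(v))$ for $v\in f$. So its complexity is bounded.

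For (a), suppose $W$ is positive on every $u$-subset of $R=f_0\cup\{z\}$. Choose $i$ with $\gamma_i(f_0)>0$. On each $u$-subset of $R$, either $\gamma_i$ or $\alpha_i$ is positive, so $y_i$ is injective there. As $u\ge2$, it is injective on $R$.

Hence $f_0$ is the only $u$-subset of $R$ on which $y_i$ sums to zero, and $\alpha_i$ is positive on all the others. Together their values of $\alpha_i$ include every variable of the block with key $(y_i(z),y_i(f_0))$ and $b\circ y_i=\sigma$ on $R$. Therefore $T(R)>0$.

For (b), we check the hypotheses of Lemma 5. Let $V$ be the vertex set of $F$. A *relation* is an equation $\sum_{v\in V}n_vy(v)=0$ with integers $|n_v|\le2$, not all zero.

*Hypothesis 1.* With probability $1-O(1/q)$ no relation holds. Then $y$ is injective on $V$ and no $j(f,z)$ lies in $y(V)$. All edges are therefore regular, and $\kappa(f,z)$ determines $(f,z)$. Each block contributes at most one variable, so $E(\emptyset)=1+O(1/q)$.

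*Hypothesis 2.* Condition on $\sum_{v\in f_0}y(v)=0$. With probability $1-O(1/q)$, the only relations are multiples of this one. Then $y$ is injective on $V$. For $f\ne f_0$ and $v\in V$, the equality $j(f,z)=y(v)$ holds exactly when
$$v\in f_0,\qquad z\notin f_0,\qquad f=(f_0\setminus\{v\})\cup\{z\}.$$
In particular every $f\ne f_0$ is regular. The pairs $(f,z)$ just described use the key $(y(z),y(f_0))$ at position $y(v)$. Every other pair has a key of its own.

So no variable is repeated, and complete blocks correspond bijectively to sets $R\in F^+$ containing $f_0$. This gives
$$E(\{f_0\})=\prod_{R\in F^+,\ R\supset f_0}T(R)^{1/(u+1)}+O(1/q).$$

*Hypothesis 3.* Two distinct edges both have sum zero with probability $q^{-2}$.

Each $R\in F^+$ contains $u+1$ edges. Lemma 5 therefore gives (b) for large $K$. ∎

**Proof of Theorem 3.** Fix $v\ge2$ and $\varepsilon>0$. Start from the zero $t$-weighting and apply Lemma 10 successively $t-u$ times, with $r=2^v$, each time conditioning on the previous weighting. We obtain a random $u$-weighting $W$ whose complexity is at most some $M$ independent of $n$.

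Put $p=1/M$ and, given $W$, include each edge $f$ independently with probability $pW(f)$. By (a), the resulting hypergraph has no clique on $t$ vertices.

Let $F\subset\binom{[n]}u$ have at most $v$ vertices and no such clique. Applying $F\mapsto F^+$ a total of $t-u$ times gives the empty family. By (b), $F$ is therefore present with probability $(1+O_t(\varepsilon))p^{e(F)}$.

Apply this to an abstract clique-free $F$ on at most $v/2$ vertices, and to two disjoint copies of $F$. Non-injective maps are negligible as $n\to\infty$, so
$$\mathbb E\Big(\frac{\hom(F,G_n)}{p^{e(F)}n^{v(F)}}-1\Big)^2=O_t(\varepsilon)+o(1).$$
For fixed $v$ there are finitely many $F$, and $\varepsilon$ is arbitrary. A sufficiently slow diagonalization gives all the required counts with $p=n^{-o(1)}$. Taking $F$ to be one edge shows that $p$ is asymptotic to the density. ∎

## 7. Proof of Theorem 4

### 7.1 Uniformity of order $s+1$ suffices

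Define the cut norm
$$\|h\|_\square=\sup\Big|\mathbb E\,h(x_1+\dots+x_s)\prod_{i=1}^su_i\Big|,$$
where each $u_i$ is a $[-1,1]$-valued function that does not depend on $x_i$. It is at most $\|h\|_{U^s}$.

We use the following known theorem [4, Theorem 5.1]; it is Zhao's version [15] of the Hahn–Banach argument of [7, 10]. *If $\|\nu-1\|_\square=o(1)$ and $0\le f\le\nu$, then $\|f-g\|_\square=o(1)$ for some $g:\mathbb Z_N\to[0,1]$.*

Consider any sequence with $\|\nu-1\|_{U^{s+1}}=o(1)$. Take $g$ as above, and put $h=(f-g)/2$ and $\mu=(\nu+1)/2$. Then $|h|\le\mu$. By the Gowers–Cauchy–Schwarz inequality, the product of $\mu$ over any fixed subset of the vertices of an $s$-dimensional cube has average $1+o(1)$.

We show that $\|h\|_{U^s}=o(1)$. The proof uses truncation, as in the densification method of [3], but treats one direction of the cube at a time.

For $0\le j\le s$, write $y=(x_i^0,x_i^1)_{i>j}$ and define
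$$H_j(x_1,\dots,x_j,y)=\prod_{\omega\in\{0,1\}^{\{j+1,\dots,s\}}}h\Big(\sum_{i\le j}x_i+\sum_{i>j}x_i^{\omega_i}\Big),\qquad
\Lambda_j=\sup\Big|\mathbb E\,H_j\prod_{i\le j}u_i\Big|.$$
Here $u_i$ is a $[-1,1]$-valued function of all the variables except $x_i$. Thus $\Lambda_s=\|h\|_\square=o(1)$ and $\Lambda_0=\|h\|_{U^s}^{2^s}$. It suffices to show that $\Lambda_j=o(1)$ implies $\Lambda_{j-1}=o(1)$.

Write $x=(x_1,\dots,x_{j-1})$ and $H=H_j$. Let $M$ be the same product with $\mu$ in place of $h$. For suitable $u_i$,
$$\Lambda_{j-1}=|\mathbb E\,H(x,z',y)D(x,z',y)|,\qquad D=\mathbb E_zH(x,z,y)\prod_{i<j}u_i.$$
Since $|H|\le M$ and $\mathbb EM=1+o(1)$, Cauchy–Schwarz gives
$$\Lambda_{j-1}^2\le(1+o(1))\Big(\mathbb ED^2+\mathbb E\,(M(x,z',y)-1)D^2\Big).\tag{6}$$

For the first term, $|D|\le\mathbb E_zM(x,z,y)$, and this majorant is within $o(1)$ of $1$ in $L^2$. If $D'$ is the truncation of $D$ to $[-1,1]$, then $\|D-D'\|_2=o(1)$ and $\|D\|_2=O(1)$. For fixed $z'$, the function $D'$ is an admissible $u_j$, because it does not depend on $z$. Hence
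$$\mathbb ED^2=\mathbb EDD'+o(1)\le\Lambda_j+o(1).$$

For the second term, expand $D^2$ and apply Cauchy–Schwarz in each of $x_1,\dots,x_{j-1}$ to remove the $u_i$. This gives
$$|\mathbb E(M-1)D^2|^{2^{j-1}}\le\mathbb E_{x^0,x^1,y}\,|R_1|R_2^2,$$
where, with $\omega$ ranging over $\{0,1\}^{j-1}$,
$$R_1=\mathbb E_z\prod_\omega\big(M(x^\omega,z,y)-1\big),\qquad R_2=\mathbb E_z\prod_\omega M(x^\omega,z,y).$$
Expanding $\mathbb ER_1^2$ gives a signed sum of averages over subsets of an $s$-cube, with signs summing to zero. So $\mathbb ER_1^2=o(1)$. The mean of a function is at most its $U^2$ norm, so
$$\mathbb ER_2^4\le\mathbb E\Big\|\prod_\omega M(x^\omega,\cdot,y)\Big\|_{U^2}^4=\|\mu\|_{U^{s+1}}^{2^{s+1}}=O(1).$$
By Cauchy–Schwarz, the second term in (6) is $o(1)$. This completes the induction.

### 7.2 Uniformity of order $s$ does not suffice

Implied constants now depend only on $s$. Let $n=2^{s-1}$, let $q$ be a large prime, and let $V\cong\mathbb F_q^D$ be the space of symmetric $n\times n$ matrices.

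For $t\ne0$, let $F_t$ be the density, relative to uniform measure on $V$, of $tvv^{\mathsf T}$ with $v$ uniform in $\mathbb F_q^n$. Fix a nonsquare $\tau$ and put $F_\pm=(F_1\pm F_\tau)/2$.

Characters of $V$ correspond to quadratic forms. At a form of rank $j$, the evaluation of Gauss sums gives $|\widehat F_1|=q^{-j/2}$ and $\widehat F_\tau=(-1)^j\widehat F_1$. There are $\Theta(q^{nj-j(j-1)/2})$ forms of rank $j$. Since $2^s=2n$,
$$\sum_{\xi\ne0}|\widehat F_+(\xi)|^{2^s}=O(1/q),\qquad
\sum_\xi|\widehat F_-(\xi)|^{2^s}=\Theta(1),\qquad
\sum_\xi|\widehat F_-(\xi)|^{2^{s+1}-2}=O(1/q).\tag{7}$$

Regard $F_\pm$ as step functions on $\mathbb T^D$ through $y\mapsto\lfloor qy\rfloor$. The Fourier coefficient at $\zeta\in\mathbb Z^D$ then has modulus
$$|\widehat F_\pm(\zeta\bmod q)|\,\kappa(\zeta),\qquad \kappa(\zeta)=\prod_i\Big|\frac{\sin(\pi\zeta_i/q)}{\pi\zeta_i/q}\Big|.$$
On each residue class modulo $q$ we have $\sum\kappa^2=1$ and $\max\kappa\ge(2/\pi)^D$. So (7) remains true on $\mathbb T^D$.

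Keep $q$ fixed and let $N\to\infty$. Put $R=\lfloor\log N\rfloor$, and define
$$P(x)=\frac{x^{s-1}}N(1,R,\dots,R^{D-1}),\qquad \nu=F_+\circ P,\qquad h=F_-\circ P,\qquad f=\frac{\nu+h}2.$$
Then $0\le f\le\nu$. Let
$$\mathcal Dh(x)=\mathbb E_{a\in\mathbb Z_N^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}h(x+\omega\cdot a).$$

Fix any nonzero integer linear forms $\phi$. By Weyl's inequality and criterion, the tuple $(P(\phi(x)))_\phi$ equidistributes in the closed subgroup whose annihilator is
$$\Big\{(\zeta_\phi):\ \sum_\phi\zeta_\phi\,\phi^{s-1}=0\Big\}.$$
Indeed, for large $N$ every other character gives a nonzero homogeneous polynomial phase modulo $N$. Each marginal of the limit is uniform, so the convergence applies to our step functions.

For the cube forms $x+\omega\cdot a$, comparison of coefficients gives $\sum_{\omega\supseteq I}\zeta_\omega=0$ for every $I\subsetneq[s]$. The annihilator therefore consists of the tuples $\zeta_\omega=(-1)^{|\omega|}\zeta$.

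The average $\|\mathcal Dh\|_2^2$ involves two cubes with their common vertex $x$ omitted. In any relation, the contribution of each cube must depend on $x$ alone. Thus each cube carries an alternating relation, and the two have opposite parameters $\pm\zeta$.

It follows that $\|\nu-1\|_{U^s}^{2^s}$, $\|h\|_{U^s}^{2^s}$ and $\|\mathcal Dh\|_2^2$ converge to the three sums in (7), taken on $\mathbb T^D$. Letting $q\to\infty$ slowly with $N$, we obtain
$$\|\nu-1\|_{U^s}=o(1),\qquad\|h\|_{U^s}=\Theta(1),\qquad\|\mathcal Dh\|_2=o(1).$$

For any $g:\mathbb Z_N\to[0,1]$ we have $h=2(f-g)-(\nu-1)+(2g-1)$. Pairing with $\mathcal Dh$ and using the Gowers–Cauchy–Schwarz inequality gives
$$\|h\|_{U^s}^{2^s}\le\big(2\|f-g\|_{U^s}+\|\nu-1\|_{U^s}\big)\|h\|_{U^s}^{2^s-1}+\|\mathcal Dh\|_2.$$
Hence $\|f-g\|_{U^s}$ is bounded below by a positive constant depending only on $s$. ∎
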